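# Consistent k-Median and k-Means with Optimal Recourse

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how many center changes are needed to maintain a good $k$-median or $k$-means solution on changing data.

Under insertions and deletions, any offline $\alpha$-approximation yields a $(1+\varepsilon)\alpha$-approximation with $\mathrm{poly}(1/\varepsilon)$ amortized changes per update. Constant *worst-case* recourse is also achievable. For $k$-median it costs a factor $3/2+\varepsilon$, and any ratio below $3/2$ forces $\Omega(k)$ changes in a single update. Under $n$ insertions with aspect ratio $\Delta$, the optimal total recourse is $\Theta(\min\{n,\,k\log(2+n\Delta/k)\})$. All our reductions are deterministic and run in polynomial time.

## 1. Introduction

### 1.1 Model

Fix a metric space $(X,d)$ and a constant integer $q\ge1$. The case $q=1$ is $k$-median and $q=2$ is $k$-means. An instance $P$ is a finite subset of $X$ with positive weights $w$. Let
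$$\mathrm{cost}(S,P)=\sum_{x\in P}w(x)\,d(x,S)^q,\qquad \mathrm{OPT}_j(P)=\inf_{S\subseteq X,\ |S|\le j}\mathrm{cost}(S,P).$$

An *update* changes the weight of one location arbitrarily, possibly from or to zero. The instance starts empty. After update $t$, the algorithm outputs a set $S_t$ of at most $k$ centers for the current instance $P_t$. The *recourse* of that update is $|S_t\triangle S_{t-1}|$.

Centers come from a set $F$ of *available* locations. Either the space is *known* and $F=X$, or it is *revealed online* and $F$ is the set of locations seen so far. We treat both cases together.

An *$\alpha$-solver* takes $(P,j)$ and returns at most $j$ available centers of cost at most $\alpha\,\mathrm{OPT}_j(P)$. Restricting centers to $P$ loses a factor of at most $2^q$, so local search [1, 11] gives a deterministic polynomial-time $O(1)$-solver in both cases. We also use a $(1+\varepsilon)$-approximation to the best single available center. Enumeration provides this when $F$ is finite, and the centroid provides it for Euclidean $k$-means.

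### 1.2 Previous results

**Insertions only.** Lattanzi and Vassilvitskii [14] introduced the problem. They gave an $O(1)$-approximation with total recourse $O(k^2\log^4 n)$ for polynomial $\Delta$, and a lower bound of $\Omega(k\log(n/k))$. Guo, Kulkarni, Li and Xian [10] obtained $O(k^2\log n\log(n\Delta))$ deterministically, also with outliers. Fichtenberger, Lattanzi, Norouzi-Fard and Svensson [8] obtained $k\,\mathrm{polylog}(n\Delta)$ with randomization. Chan, Jiang, Wu and Zhao [5] obtained ratio $(1+\varepsilon)\alpha^2$ with recourse $k\,\mathrm{polylog}\,n$.

**Insertions and deletions.** Constant worst-case recourse is known for $k$-center [13, 9]. For $k$-median, the known bounds and ours are as follows.

| Source | Ratio | Recourse per update |
|---|---|---|
| Bhattacharya et al. [3] | $O(1/\varepsilon)$ | $\tilde O(k^\varepsilon)$ amortized |
| Bhattacharya, Costa, Farokhnejad [2] | $O(1)$ | $O(\log^2\Delta)$ amortized |
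| Fan [7] | $O(1)$ | $O(\log^3\Delta)$ worst case |
| **Theorem 1** | $(1+\varepsilon)\alpha$ | $O(1/\varepsilon^2)$ amortized |
| **Theorem 2** | $(3/2+\varepsilon)\alpha$ | $\mathrm{poly}(\alpha/\varepsilon)$ worst case |

The algorithms of [2, 7] also have $\tilde O(k)$ update time, whereas ours take polynomial time. Buchbinder, Levin and Yang [4] study competitive recourse, allowing more than $k$ centers.

### 1.3 New results

Throughout, $0<\varepsilon\le1/2$ and an $\alpha$-solver is given. Hidden constants may depend on $q$. Apart from calls to the two offline routines, all algorithms are deterministic and run in polynomial time.

**Theorem 1 (amortized recourse).** One can maintain a $(1+\varepsilon)\alpha$-approximation with total recourse $O(t/\varepsilon^{q+1})$ over the first $t$ updates. Starting from a nonempty instance adds $O(k)$.

**Theorem 2 (worst-case recourse).** Let $c_q=(3^q+3)/4$, so that $c_1=3/2$.

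- (a) One can maintain a $(c_q+\varepsilon)\alpha$-approximation with recourse $\mathrm{poly}(\alpha/\varepsilon)$ in every update.
- (b) For $q=1$ and $k\ge4/\varepsilon$, maintaining ratio $3/2-\varepsilon$ requires worst-case recourse at least $2\sqrt\varepsilon\,k$. This holds even if the metric and all updates are known in advance.

**Corollary 3.** There is a deterministic polynomial-time $O(1)$-approximation with $O(1)$ worst-case recourse whose centers always lie in the current instance.

**Theorem 4 (insertions only).** Suppose $n\ge k$ unit-weight points are inserted, repetitions allowed, and nonzero distances between them lie in $[1,\Delta]$.

- (a) One can maintain a $(1+\varepsilon)\alpha$-approximation with total recourse $\mathrm{poly}(\alpha/\varepsilon)\cdot k\log(2+n\Delta/k)$.
- (b) For $k\ge2$, every constant-factor approximation needs total recourse $\Omega(\min\{n,\,k\log(2+n\Delta/k)\})$. The better of Theorem 1 and part (a) matches this bound.

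**Corollary 5 (outliers).** In the setting of Theorem 4, fix $z\ge1$. A deterministic polynomial-time algorithm maintains at most $k$ centers among the arrived points with total recourse $O(k\log(2+n\Delta))$. After discarding $O(z)$ points, their cost is $O(1)$ times the optimum with $z$ outliers.

With an exact solver, Theorems 1 and 2 show that the best $k$-median ratio compatible with constant recourse is $1+\varepsilon$ in the amortized sense and $3/2+\varepsilon$ in the worst case. On a known finite metric, the algorithm of [6] gives polynomial-time ratios $2+\varepsilon$ and $3+\varepsilon$ respectively, with high probability. Corollary 5 improves the bound of [10] by a factor $k\log n$.

### 1.4 Approach

Following [8, 3, 2], we keep $m$ center slots spare, open updated locations in them, and recompute when they run out. The difficulty is to show that recomputing changes only $O(m+1)$ centers. Earlier work uses the *robust centers* of [8], which are tied to a distance scale and must be repaired as scales drift. Those repairs cause the $\log\Delta$ factors.

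We define robustness without reference to an external scale (Section 2). We then show that when only $m$ slots can be spared, all but $O(m+1)$ clusters are so concentrated that their robust centers remain robust with no repair (Section 3). The worst-case result adds an interpolation between two solutions that is optimal for $k$-median (Section 5). The insertion-only result adds a packing argument that amortizes across all values of the optimum (Section 6).

We write $B(x,\rho)$ for a closed ball. The *cells* of a center set partition $P$ by nearest center. If $P$ and $P'$ agree outside a set $Y$ of locations, then opening $Y$ gives the lazy-update inequalities of [3]:
$$\mathrm{cost}(S\cup Y,P')\le \mathrm{cost}(S,P),\qquad \mathrm{OPT}_{j+|Y|}(P')\le \mathrm{OPT}_j(P).\tag{1}$$
We prove ratios with $1+O(\varepsilon)$ in place of $1+\varepsilon$. Rescaling $\varepsilon$ gives the stated theorems.

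## 2. Scale-free robust centers

For a nonempty weighted set $U$, let $\|s\|_U=(\mathrm{cost}(\{s\},U)/w(U))^{1/q}$. Minkowski's inequality gives
$$\big|\|s\|_U-\|f\|_U\big|\le d(s,f)\le\|s\|_U+\|f\|_U.\tag{2}$$
Also, $\|s\|_{U\cap B(s,\rho)}\le\|s\|_U$ whenever the intersection is nonempty.

Call $s\in F$ *near-optimal* for $U$ if $\|s\|_U\le(1+\varepsilon)\|f\|_U$ for all $f\in F$. Adding far points preserves this property with no loss.

**Lemma 6.** Let $s$ be near-optimal for $U_0\subseteq U$. If $d(x,s)\ge(4/\varepsilon)\|s\|_U$ for all $x\in U\setminus U_0$, then $s$ is near-optimal for $U$.

*Proof.* It suffices to consider $f$ with $\|f\|_U<\|s\|_U$. Then $d(s,f)\le2\|s\|_U$ by (2). So each $x\in U\setminus U_0$ has
$$d(x,f)\ge(1-\varepsilon/2)\,d(x,s)\ge d(x,s)/(1+\varepsilon).$$
Hence $s$ costs at most $(1+\varepsilon)^q$ times as much as $f$ on $U\setminus U_0$. The same holds on $U_0$ by assumption. ∎

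Put $A=20/\varepsilon$.

**Definition.** A point $s\in F$ is *robust* for a weighted set $C$ if there is a *witness* $\rho_0\ge0$ with $C\cap B(s,\rho_0)\neq\emptyset$ such that

- (R1) $\rho_0\le A\,\|s\|_{C\cap B(s,\rho_0)}$;
- (R2) $s$ is near-optimal for $C\cap B(s,\rho)$ for every $\rho\ge\rho_0$.

In particular, a robust center is near-optimal for $C$.

**Lemma 7 (existence).** Every nonempty $C$ has a robust center. One can be found with at most $|C|$ single-center computations.

*Proof.* We use induction on the number of locations in $C$. Let $o$ be near-optimal for $C$, let $a=\|o\|_C$, and let $x\in C$ be farthest from $o$. If $d(x,o)\le Aa$, then $o$ is robust with witness $d(x,o)$. This covers $|C|=1$.

Otherwise, let $s$ be robust for $C-x$ with witness $\rho_0$. We show that it is robust for $C$ with the same witness. By (2),
$$d(s,o)\le\|s\|_{C-x}+\|o\|_{C-x}\le3\|o\|_{C-x}\le3a.$$
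Thus $\|s\|_C\le4a$, and $d(x,s)\ge(A-3)a\ge(4/\varepsilon)\|s\|_C$.

Let $U=C\cap B(s,\rho)$ with $\rho\ge\rho_0$. If $x\notin U$, nothing has changed. If $x\in U$, then $d(x,s)\ge(4/\varepsilon)\|s\|_U$. So Lemma 6 gives (R2), and $\|s\|_U\ge\|s\|_{U-x}$ preserves (R1). ∎

**Lemma 8 (locality).** Let $s$ be robust for $C$ with respect to $F$, and let $F'\supseteq F$. Suppose that for some $\rho\ge A\max\{\|s\|_C,\|s\|_{C'}\}$, the weighted sets $C,C'$ agree on $B(s,\rho)$, and so do $F,F'$. Then $s$ is robust for $C'$ with respect to $F'$.

*Proof.* The witness satisfies $\rho_0\le A\|s\|_C\le\rho$, so (R1) carries over.

For (R2), let $U=C'\cap B(s,\rho')$ with $\rho'\ge\rho_0$. Then $s$ is near-optimal for $U$ with respect to $F$. This is immediate if $\rho'\le\rho$, and otherwise follows from Lemma 6 with $U_0=C\cap B(s,\rho)$. Finally, any $f\in F'\setminus F$ has $\|f\|_U\ge\rho-\|s\|_U\ge\|s\|_U$. ∎

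## 3. Plans and their stability

A *plan* for $P$ is a triple $(m,O,T)$, computed as follows.

1. Let $G_{2k}$ be the solver's output for $2k$ centers. For $j=2k-1,\dots,1$, let $G_j$ be the cheapest set of size at most $j$ among the solver's output for $j$ centers, the set $G_{j+1}$, and the sets obtained by removing one center from $G_{j+1}$. Write $g_j=\mathrm{cost}(G_j,P)$.
2. Let $m$ be the least integer in $[0,k-2]$ with $g_{k-m-1}>(1+\varepsilon)g_{k+m+1}$, and let $O$ be the cheaper of $G_{k-m}$ and $G_{k-m-1}$. If there is no such integer, let $m=k-1$ and $O=G_1$.
3. Form $T$ by choosing a robust center for each nonempty cell of $O$. If a center of the previous plan, with the cell it was chosen for, satisfies the hypothesis of Lemma 8 for the new cell, reuse such a center. Otherwise use Lemma 7.

We always write $M=m+1$. By minimality of $m$ we have $g_{k-m}\le(1+\varepsilon)g_{k+m}$, so
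$$|T|\le|O|\le k-m,\qquad \mathrm{cost}(O,P)\le(1+\varepsilon)\alpha\,\mathrm{OPT}_{k+m}(P).\tag{3}$$
Put $\alpha'=(1+\varepsilon)^{q+1}\alpha$. Near-optimality and (1) give
$$\mathrm{cost}(T,P)\le\alpha'\,\mathrm{OPT}_k(P')\quad\text{whenever $P'$ differs from $P$ in at most $m$ locations.}\tag{4}$$

Set
$$\delta=\frac1{80A},\qquad K=\frac{2^{q+3}}{\varepsilon\,\delta^q}=O(\varepsilon^{-q-1}).$$
The next lemma says that if few slots can be spared, then almost all clusters have a heavy, isolated core.

**Lemma 9 (anchors).** Suppose $m\le k-2$. There are a number $v>0$ and at least $k-m-KM$ points $r$, called *anchors*, with radii $\sigma_r>0$, such that the following hold for $\kappa=v/(KM)$.

- (a) $\mathrm{cost}(O,P)\le v$ and $\mathrm{OPT}_{k+M}(P)\le v$.
- (b) The *zones* $\{y:d(y,r)<\sigma_r/2\}$ are pairwise disjoint.
- (c) The *core* $P\cap B(r,\delta\sigma_r)$ has weight at least $\kappa/(\delta\sigma_r)^q$.

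*Proof.* Let $v=g_{k-M}>0$ and $\zeta=\varepsilon v/(4M)$. Then $g_{k+M}<v/(1+\varepsilon)\le v-2M\zeta$. Take the least $i\in[1,2M]$ with $g_{k-M+i}\le v-i\zeta$, and put $j=k-M+i$. Then $g_j\le v$ and $g_{j-1}-g_j\ge\zeta$. This gives (a), since $j\le k+M$ and $\mathrm{cost}(O,P)\le g_{k-M}$.

Let $R=G_j$. By Step 1, $|R|=j\ge k-m\ge2$, and removing any center of $R$ raises its cost by at least $\zeta$. Put $\sigma_r=d(r,R-r)$, which gives (b). The anchors are the centers of $R$ whose cells cost at most $\kappa$. This excludes at most $v/\kappa=KM$ centers.

Let $W$ be the weight of the cell of an anchor $r$. Reassigning that cell to the nearest other center shows that $\zeta\le2^{q-1}(\kappa+W\sigma_r^q)$. Since $\kappa=\delta^q\zeta/2^{q+1}$, we get $W\sigma_r^q\ge\zeta/2^q$. Equivalently, $W\ge2\kappa/(\delta\sigma_r)^q$. The part of the cell outside the core has weight at most $\kappa/(\delta\sigma_r)^q$, which proves (c). ∎

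A solution with no center within $2\delta\sigma_r$ of $r$ pays at least $\kappa$ on the core of $r$. Cores are disjoint, so we obtain:

> **(∗)** Suppose $P'$ agrees with $P$ outside $Y$, and $\mathrm{cost}(S,P')\le cv$. Among the anchors whose zones avoid $Y$, at most $cKM$ have $d(r,S)>2\delta\sigma_r$.

**Lemma 10 (stability).** Let $(m,O,T)$ and $(m',O',T')$ be consecutive plans, for $P$ and $P'$. Let $Y$ be the set of locations updated between them. Then
$$|T\triangle T'|\le28K\max\{M,M'\}+6|Y|.$$

*Proof.* If $M=k$ or $M'=k$, the claim is trivial. Otherwise apply Lemma 9 to both plans, and use the anchors of the one with the larger $v$. Let $h=v/\kappa$ for that plan, so $h\le K\max\{M,M'\}$. There are at least $k-2h$ anchors, and both $\mathrm{cost}(O,P)$ and $\mathrm{cost}(O',P')$ are at most $v$.

Call an anchor $r$ *good* if:

1. its zone avoids $Y$, and there are $o\in O$ and $o'\in O'$ within $2\delta\sigma_r$ of $r$;
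2. its zone contains exactly one center of $O$ and exactly one center of $O'$;
3. the cell $C$ of $o$ in $P$ and the cell $C'$ of $o'$ in $P'$ each cost at most $\kappa$.

By (∗), at least $k-g$ anchors satisfy condition 1, where $g=4h+|Y|$. Their zones are disjoint and $|O|,|O'|\le k$, so at most $2g$ of them fail condition 2. At most $2h$ fail condition 3. Hence at least $k-14h-3|Y|$ anchors are good.

Fix a good anchor $r$ and write $\sigma=\sigma_r$. The two instances agree on its zone, as do the two sets of available locations. By conditions 1 and 2, both $C$ and $C'$ contain all input points in $B(r,\sigma/5)$. In particular they contain the core, so condition 3 gives $\|o\|_C\le\delta\sigma$ and $\|o'\|_{C'}\le\delta\sigma$.

Let $s\in T$ be the robust center chosen for $C$. Near-optimality and (2) give, in turn,
$$\|s\|_C\le2\delta\sigma,\quad d(s,o)\le3\delta\sigma,\quad d(s,r)\le5\delta\sigma,\quad d(s,o')\le7\delta\sigma,\quad\|s\|_{C'}\le8\delta\sigma.$$
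Take $\rho=\sigma/10=8A\delta\sigma$. Then $B(s,\rho)\subseteq B(r,\sigma/5)$, so the hypothesis of Lemma 8 holds. Step 3 therefore reuses a center of $T$ for $C'$.

The reused center is near-optimal for $C'$, so by the same calculation it lies within $5\delta\sigma$ of $r$. Distinct good anchors thus give distinct points of $T\cap T'$. Since $|T|,|T'|\le k$, we get $|T\triangle T'|\le28h+6|Y|$. ∎

For worst-case bounds we also need that $M$ changes gradually. Put $\Gamma=4\alpha K$.

**Lemma 11.** If $P$ and $P'$ agree outside $Y$, then any plans for them satisfy $M'\le\Gamma M+|Y|$.

*Proof.* We may assume $M<k$ and $m'\ge M+|Y|$, since otherwise the claim is immediate. By (3), (1) and Lemma 9(a) for $P$,
$$\mathrm{cost}(O',P')\le2\alpha\,\mathrm{OPT}_{k+M}(P)\le2\alpha v.$$
By (∗), $O'$ meets at least $k-m-KM-|Y|-2\alpha KM$ disjoint zones. Comparing with $|O'|\le k-m'$ gives the claim. ∎

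## 4. Amortized recourse: proof of Theorem 1

Let $Y(s,t]$ be the set of locations updated at times $s+1,\dots,t$. Epoch $e$ starts at time $t_e$, with $t_0=0$. At that time, compute a plan $(m_e,O_e,T_e)$ for $P_{t_e}$ and set $t_{e+1}=t_e+M_e$. For $t_e\le t<t_{e+1}$, output
$$S_t=T_e\cup Y(t_e,t].\tag{5}$$
By (1), (3) and (4), we have $|S_t|\le k$ and $\mathrm{cost}(S_t,P_t)\le\alpha'\,\mathrm{OPT}_k(P_t)$.

The total recourse is at most twice the number of center openings. Inside an epoch, each update opens at most one center. By Lemma 10, the start of epoch $e\ge1$ opens at most $34K(M_{e-1}+M_e)$ centers. Summed over the epochs completed by time $t$, this is $O(Kt)$.

The start of the one unfinished epoch opens at most $|T_e|\le k$ centers. If the instance began empty, this number is also at most $t$, because $T_e$ has at most one center per nonempty cell. The initial plan opens at most $k$ centers, and none if the instance began empty. ∎

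## 5. Worst-case recourse

### 5.1 Moving between two solutions

We spread each change of plan over an epoch, as Fan [7] does. The intermediate solutions must remain cheap. The next lemma uses the stars familiar from bipoint rounding [12, 15].

**Lemma 12 (interpolation).** Let $T,T'$ have size at most $k'$ and cost at most $\beta$ on $P$. Let $H=|T\triangle T'|$, and let $J$ be a power of two. In time polynomial in the input and $J$, one can transform $T$ into $T'$ by $H$ single openings and closings so that every intermediate set has
$$\text{size}\le k'+6J^3+4H/J\qquad\text{and}\qquad\text{cost}\le(c_q+3^{q+1}/J)\,\beta.$$

*Proof.* If $P$ is empty, do all closings first. So assume $P\ne\emptyset$ and $H>0$.

For $x\in P$, let $s(x)\in T$ and $s'(x)\in T'$ be nearest centers, at distances $a_x$ and $b_x$. Put $u_x=w(x)(2a_x+b_x)^q$ and $U=\sum_xu_x$. By Minkowski's inequality, $U\le3^q\beta$. Give each $y\in T\triangle T'$ the *mass*
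$$\nu(y)=\frac1H+\frac1U\sum_{x:\ y\in\{s(x),s'(x)\}}u_x,$$
omitting the second term if $U=0$. The total mass is at most 3.

*Items.* For $s\in T\setminus T'$, let $\pi(s)$ be a nearest point of $T'$. The *star* of a root $f\in T'\setminus T$ is $\{f\}\cup\pi^{-1}(f)$.

Let $\theta=J^{-3}$. *Pin* every root whose star has mass above $\theta$, and every $s\in T\setminus T'$ of mass above $\theta$. At most $6J^3$ points are pinned. Partition the unpinned points of $T\triangle T'$ into *items*: the stars with unpinned roots, and singletons for the remaining points. Every item has mass at most $\theta$.

*The path.* Give the items 4-wise independent uniform labels in $\{1,\dots,J\}$. For $0\le j\le J$, let $Z_j$ consist of

- $T\cap T'$ and all pinned points;
- the points of $T'\setminus T$ in items with label at most $j$;
- the points of $T\setminus T'$ in items with label greater than $j$.

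Follow the sequence $T,\ Z_0,\ Z_0\cup Z_1,\ Z_1,\ \dots,\ Z_{J-1}\cup Z_J,\ Z_J,\ T'$, changing one center at a time. Each point of $T\triangle T'$ changes exactly once. Every intermediate set contains one of $T,T',Z_1,\dots,Z_J$ and is contained in some $Z_{j-1}\cup Z_j$. So it suffices to bound $\mathrm{cost}(Z_j,P)$ and $|Z_{j-1}\cup Z_j|$ for $1\le j\le J$.

*Expectations.* Fix $j$ and let $\tau=j/J$. If $s(x)\notin Z_j$, then $\pi(s(x))\in Z_j$, and this point is within $2a_x+b_x$ of $x$. Define $V_x$ as the minimum of the following values: $u_x$; $w(x)a_x^q$ if $s(x)\in Z_j$; and $w(x)b_x^q$ if $s'(x)\in Z_j$. Then $\mathrm{cost}(Z_j,P)\le\sum_xV_x$.

If $s(x)$ and $s'(x)$ lie in two different items, independence gives
$$\mathbb E V_x\le w(x)\big[\tau b_x^q+(1-\tau)^2a_x^q\big]+\tau(1-\tau)u_x.$$
Otherwise they share an item, or one of them is always open. Then $\mathbb EV_x\le w(x)[\tau b_x^q+(1-\tau)a_x^q]$, which implies the same bound. Summing over $x$,
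$$\mathbb E\sum_xV_x\le\big(1+(3^q-1)\tau(1-\tau)\big)\beta\le c_q\beta.$$
Also,
$$\mathbb E|Z_{j-1}\cup Z_j|\le(1-\tau)|T|+\tau|T'|+6J^3+H/J\le k'+6J^3+H/J.$$

*Concentration.* Each $V_x$ lies in $[0,u_x]$ and depends on at most two labels. Two such variables are independent if they share no item. Hence
$$\mathrm{Var}\sum_xV_x\le\sum_{\text{items }I}(\nu(I)U)^2\le3\theta U^2.$$
An item $I$ has at most $\nu(I)H$ points, so likewise $\mathrm{Var}\,|Z_{j-1}\cup Z_j|\le3\theta H^2$.

By Chebyshev's inequality, these two quantities exceed their means by more than $3U/J$ and $3H/J$, respectively, with probability at most $1/(3J)$ each. With probability at least $1/3$, none of these $2J$ events occurs, and then the stated bounds hold.

To find such a labeling deterministically, enumerate the standard 4-wise independent family given by polynomials of degree at most 3 over a binary field of size $O(H+J)$. ∎

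### 5.2 Proof of Theorem 2(a)

Compute plans as in Section 4, but give epoch $e$ the length $n_e=\lceil M_e/(16\Gamma)\rceil$. Then $n_e\le M_e$, and $n_e\le M_e/2$ unless $M_e=1$. Applying Lemma 11 in both directions shows that $M_{e-1}$ and $M_e$ are within a factor $2\Gamma$ of each other.

We maintain the invariant that the last output of every epoch is given by (5). In epoch 0 we use (5) throughout.

For $e\ge1$, let $\mu=\min\{M_{e-1},M_e\}$ and $T^-=T_{e-1}\cup Y(t_{e-1},t_e]$. The set $T^-$ differs from the previous output in at most one point. With $\Lambda=70K\Gamma$, Lemma 10 and the choice of epoch lengths give
$$H:=|T^-\triangle T_e|\le\Lambda\mu,\qquad n_{e-1}+n_e\le\mu/4+2.$$
Let $J$ be the least power of two with $J\ge16\Lambda$. Note that $3^{q+1}/J\le\varepsilon$.

**Case 1: $\mu<12J^3+4$.** Switch to $T_e$ at once and use (5). The switch has recourse at most $\Lambda(12J^3+4)+1$.

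**Case 2: $\mu\ge12J^3+4$.** Apply Lemma 12 to $T^-$ and $T_e$ on $P_{t_e}$. At each time $t$ of the epoch, advance up to $\lceil H/n_e\rceil$ steps along the path, reaching a set $Z$. Output $Z\cup Y(t_e,t]$. The path is completed within the epoch, and the recourse is at most $16\Gamma\Lambda+2$ per update.

The output has size at most
$$(k-\mu+1+n_{e-1})+6J^3+\mu/4+(n_e-1)\le k-\mu/2+6J^3+2\le k.$$

For the cost, note that $t-t_{e-1}\le\mu/4+1\le m_{e-1}$ and $t-t_e\le m_e$. By (1) and (4), both $\mathrm{cost}(T^-,P_{t_e})$ and $\mathrm{cost}(T_e,P_{t_e})$ are at most $\alpha'\mathrm{OPT}_k(P_t)$. By Lemma 12 and (1), the output costs at most $(c_q+\varepsilon)\alpha'\mathrm{OPT}_k(P_t)$. ∎

### 5.3 Proof of Theorem 2(b)

Take the shortest-path metric of the graph with vertices $a_i$, $b_j$, $p_{ij}$ for $i,j\in[k]$, where $p_{ij}$ is adjacent to $a_i$ and $b_j$. Use unit updates to do the following:

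1. put weight 1 on every $p_{ij}$;
2. raise every $a_i$ to weight $2k^2$;
3. lower every $a_i$ to weight 0;
4. raise every $b_j$ to weight $2k^2$.

The optimum is always at most $k^2$. So the algorithm must hold all the $a_i$ after stage 2, and all the $b_j$ after stage 4.

Suppose its worst-case recourse is $\rho$. Let $xk$ and $yk$ be the numbers of open $a$'s and open $b$'s. The difference $x-y$ moves from $1$ to $-1$ in steps of at most $\rho/k$. So at some time in between, $|x-y|\le\rho/(2k)$. Consider that time.

Let row $i$ be $\{a_i,p_{i1},\dots,p_{ik}\}$, and let column $j$ be $\{b_j,p_{1j},\dots,p_{kj}\}$. An unopened $p_{ij}$ pays at least 1. It pays at least 2 if $a_i$ and $b_j$ are both closed. It pays at least 3 if its row and column contain no center.

At least $yk$ rows and at least $xk$ columns contain no center. At most $k$ of the $p_{ij}$ are open. Therefore
$$\frac{\mathrm{cost}}{k^2}\ \ge\ 1+(1-x)(1-y)+xy-\frac2k\ \ge\ \frac32-\frac{(x-y)^2}2-\frac2k\ \ge\ \frac32-\frac{\rho^2}{8k^2}-\frac\varepsilon2.$$
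Ratio $3/2-\varepsilon$ thus forces $\rho\ge2\sqrt\varepsilon\,k$. ∎

### 5.4 Proof of Corollary 3

Run the algorithm of Theorem 2(a) with a deterministic $O(1)$-solver, and project its output $S$ onto $P$. Such a projection appears in [3]. We include a worst-case argument.

Give centers $s\in S$ distinct *proxies* in $P$, counting a missing proxy as infinitely far away. Maintain the invariant that no unused point of $P$ is strictly closer to any $s$ than its proxy is. Output the proxies. Each $x\in P$ is then a proxy or lies within $2d(x,S)$ of one, so the cost grows by a factor of at most $2^q$.

When a center is added, or its proxy is deleted from $P$, give it the nearest unused point, if there is one.

When a point is inserted, or is freed by the removal of a center, only that point can violate the invariant. If it does, make it the proxy of a center that prefers it, and repeat with the proxy just freed, if any. Each repetition strictly improves one center's proxy, so there are at most $|S||P|$ repetitions. The net effect on the set of proxies is at most one addition and one removal.

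Thus each change to $S$ or $P$ causes at most two changes to the output. ∎

## 6. Insertions only

We split the stream into $O(\log(2+n\Delta/k))$ rounds, for fixed $\alpha$ and $\varepsilon$. Each round is simulated accurately by fewer than $k$ weighted updates. In this section, repeated arrivals at one location count as distinct points.

### 6.1 Levels and scores

We maintain a *price* $\lambda$, which changes only by doubling. A *phase* is the period, possibly empty, during which it has a given value. Let $r_i=(\lambda/2^i)^{1/q}$, always at the current price.

When a point $x$ arrives, its *level* $i(x)$ is the least $i\ge0$ such that fewer than $2^i$ earlier points of level $i$ lie in $B(x,r_i)$. Its *score* is $2^{-i(x)}$. Levels never change. They are an online analogue of the radii of Mettu and Plaxton [16].

The point of the next lemma is that the number of phases and the logarithm are added rather than multiplied.

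**Lemma 13.** Suppose there are $L$ phases, and at the end of each, the points so far have a $k$-center set of cost $O(k\lambda)$. Then the total score is $O\big(kL+k\log(2+n/k)\big)$.

*Proof.* Let $I=\lceil\log_2(2+n/k)\rceil$. Levels above $I$ contribute at most $n/2^I\le k$.

For each $i\le I$, greedily color the points of level $i$ with $2^i$ colors. Each point $x$ gets a color different from all earlier level-$i$ points in $B(x,r_i)$ at its arrival. Let $X_i$ be the class of a uniformly random color. Then $\mathbb E|X_i|$ is the total score of level $i$.

For the analysis, maintain $N_i\subseteq X_i$ as follows. Points of $X_i$ join $N_i$ when they arrive. At the end of each phase, keep a maximal $2^{1/q}r_i$-separated subset of $N_i$ and *discard* the rest. Here "$\rho$-separated" means that all pairwise distances exceed $\rho$. Thus $N_i$ is always $r_i$-separated. We claim that each phase discards $O(k)$ points in expectation, over all levels together.

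Fix the end of a phase, just before discarding. Let $O$ be a set of at most $k$ centers of cost $O(k\lambda)$. Call $x\in N_i$ *far* if $d(x,O)>r_i/4$, and *near* otherwise.

A level-$i$ point with $d(x,O)>r_i/4$ belongs to $X_i$ with probability
$$2^{-i}=r_i^q/\lambda\le4^qd(x,O)^q/\lambda.$$
So the expected number of far points, over all levels, is $O(k)$.

Map each near point of $N_i$ to its nearest center in $O$. This map is injective and its image is $(r_i/2)$-separated. Form one group for each kept point of $N_i$, and attach each discarded point to a kept point within distance $2r_i$. If group $G$ has $n_G$ near points, put
$$D_i=\sum_G\max\{n_G-1,0\}.$$
The number of points discarded at level $i$ is at most $D_i$ plus the number of far points of $N_i$.

Let $f(\rho)\le k$ be the largest size of a $\rho$-separated subset of $O$. We show that
$$D_i\le f(r_i/2)-f(8r_i).\tag{6}$$
Take a largest $8r_i$-separated subset of $O$. Delete those of its points that lie within $r_i/2$ of an image, and then add all the images. The result is $(r_i/2)$-separated.

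A point deleted because of group $G$ lies within $3r_i$ of the kept point of $G$. So each group with $n_G\ge1$ causes at most one deletion and $n_G$ additions. This proves (6).

Since $8r_i=r_{i-4q}/2$, the bounds (6) telescope to $\sum_iD_i\le4qk$. This proves the claim.

After the last phase, each $N_i$ has at most $k$ near points, and there are $O(k)$ far points in total in expectation. Hence $\sum_{i\le I}\mathbb E|X_i|=O(kL+kI)$. ∎

### 6.2 Rounds

Let $\eta=\varepsilon^q/(2^{q+2}\alpha)$. A new *round* starts at time $t$ in two cases: the price changed at time $t$, or the points that arrived after the start of the current round, including the one at time $t$, have total score at least $\eta k$. We then set $Q=P_t$, clear all pending points, and restart the algorithm of Theorem 1 on $Q$.

Every later arrival in the round is first marked *pending*. We then apply the following rule as long as possible:

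> If a pending point $x$ of level $i$ has at least $\eta2^i$ pending level-$i$ points in $B(x,2r_{i-1})$, counting itself, unmark these points and add their total weight to $Q$ at location $x$.

Each application is a single update to $Q$ and uses up score at least $\eta$. So a round has fewer than $k$ updates. By Theorem 1, its recourse is $O(Kk)$, including the restart. Under the hypothesis of Lemma 13, the total recourse is therefore
$$O\big((K/\eta)\cdot k\,(L+\log(2+n/k))\big).\tag{7}$$

**Lemma 14.** Write $\Phi(S,P)=\mathrm{cost}(S,P)^{1/q}$, and let $\xi=(2^{q+1}\eta k\lambda)^{1/q}$. At every time $t$ and for every nonempty $S$,
$$\Phi(S,Q)\le\Phi(S,P_t)+\xi,\qquad(1-\varepsilon)\,\Phi(S,P_t)\le\Phi(S,Q)+2\xi.$$
If $2r_{-1}$ is below the least nonzero distance between input points, both inequalities hold with $\xi=0$.

*Proof.* The points that arrived after the start of the round satisfy
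$$\sum_x(2r_{i(x)-1})^q=2^{q+1}\lambda\sum_x2^{-i(x)}\le\xi^q.$$
Let $E$ be the set of pending points. The instance $Q$ arises from $P_t\setminus E$ by moving each such arrival at most $2r_{i(x)-1}$. By Minkowski's inequality, $|\Phi(S,Q)-\Phi(S,P_t\setminus E)|\le\xi$. This gives the first inequality.

Points of level 0 are unmarked at once. A pending point $x$ of level $i\ge1$ has, by the definition of its level, $2^{i-1}$ points of level $i-1$ within distance $r_{i-1}$. Spread the unit weight of $x$ evenly over them.

The points that send weight to a given $y$ all have the same level $i$ and are pairwise within $2r_{i-1}$. Since the rule does not apply, there are fewer than $\eta2^i$ of them. So $y$ receives weight less than $2\eta$. By Minkowski's inequality,
$$\Phi(S,E)\le\xi+(2\eta)^{1/q}\,\Phi(S,P_t)\le\xi+\varepsilon\,\Phi(S,P_t).$$
Together with $\Phi(S,P_t)\le\Phi(S,P_t\setminus E)+\Phi(S,E)$, this gives the second inequality. In the last case of the lemma, all the moves above have length zero. ∎

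The output $S_t$ is an $\alpha'$-approximation for $Q$. So Lemma 14 gives
$$(1-\varepsilon)\,\Phi(S_t,P_t)\le(\alpha')^{1/q}\big(\mathrm{OPT}_k(P_t)^{1/q}+\xi\big)+2\xi.\tag{8}$$

### 6.3 Proof of Theorem 4

**(a)** Start with $\lambda=8^{-q}$. At each arrival, before assigning its level, run the solver on $P_t$ with $k$ centers. Double $\lambda$ until the returned cost is at most $k\lambda$.

The hypothesis of Lemma 13 holds, and $L=O(\log\alpha+\log(2+n\Delta/k))$. So (7) gives the recourse bound.

At the initial price, $2r_{-1}<1$, and we may take $\xi=0$. After a doubling, $k\lambda\le2\alpha\,\mathrm{OPT}_k(P_t)$, because $\mathrm{OPT}_k$ is monotone under insertions. Then $\xi\le\varepsilon\,\mathrm{OPT}_k(P_t)^{1/q}$. In both cases, (8) gives ratio $(1+O(\varepsilon))\alpha$.

**(b)** We use geometrically growing blocks, in the spirit of [14]. Let $c$ be the approximation ratio and $b=\lceil2c\rceil+1$. Block $j$ has $k-1$ locations with $w_j$ points each. Distinct locations in blocks $j'\le j$ are at distance $D_j$, where $D_j$ is nondecreasing and $w_jD_j^q=b^{j-1}$. This is an ultrametric. Insert the blocks in order.

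After block $j$, opening that block and one location of block 1 costs at most $(k-1)b^{j-1}/(b-1)$. Each unopened location of block $j$ costs at least $b^{j-1}$. So the algorithm must open at least half of every block, which costs recourse $\Omega(k)$ per block.

Taking $D_j=1$ allows $\Omega(\log(2+n/k))$ blocks. Taking $w_j=1$ allows $\Omega(\min\{n/k,\ 1+\log\Delta\})$ blocks. The better of the two choices gives the bound. ∎

### 6.4 Proof of Corollary 5

As in [10], we truncate distances at a growing penalty. Fix $\varepsilon=1/2$ and a deterministic solver for general metrics with $\alpha=O(1)$ that opens only input points. At price $\lambda$, run Sections 6.1 and 6.2 in the metric $\min\{d,p\}$, where $p^q=k\lambda/z$. This metric is fixed within each round.

Start with $\lambda=c_0/k$, for a small constant $c_0$ chosen below. At each arrival, double $\lambda$ while the solver's truncated cost exceeds $2\alpha k\lambda$.

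Let $\mathrm{opt}_t$ be the optimum with $z$ outliers and centers anywhere in $X$. It is nondecreasing in $t$. The truncated optimum is at most $\mathrm{opt}_t+k\lambda$, so no doubling occurs when $k\lambda\ge\mathrm{opt}_t$. Hence
$$k\lambda=c_0\quad\text{or}\quad k\lambda<2\,\mathrm{opt}_t.$$
In particular, $L=O(\log(2+n\Delta))$.

*Recourse.* We check that Lemma 13 still holds. Doubling $\lambda$ at most doubles truncated costs, so the truncated optimum is at most $2\alpha k\lambda$ at the end of every phase, including empty ones. The ratio $r_i/p$ does not depend on $\lambda$, so there are two kinds of levels.

- A level with $r_i\ge p$ contains at most $2^i$ points, so its total score is at most 1.
- For a level with $r_i<p$, balls of radius $r_i$ are the same in both metrics, and we run the proof in $d$. That proof uses the cost of $O$ only to count far points. A far point also has truncated distance more than $r_i/4$ from $O$, so the count remains valid.

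Thus (7) bounds the recourse by $O(k\log(2+n\Delta))$.

*Quality.* By (8), the output has truncated cost at most $Ck\lambda$, for a constant $C$ that does not depend on $c_0$. So at most $Cz$ points are at distance $p$ or more from the output. Discard them. The remaining points have true cost at most $Ck\lambda$.

If $k\lambda<2\,\mathrm{opt}_t$, this cost is $O(\mathrm{opt}_t)$. Otherwise it is at most $Cc_0$, and we choose $c_0<1/C$. Centers are input points and nonzero distances are at least 1, so the cost is then zero. ∎

## 7. Open questions

Three questions remain. Can constant recourse be combined with $\tilde O(k)$ update time? What is the exact worst-case threshold for $k$-means, where Theorem 2 gives the upper bound 3? Does Corollary 5 hold when exactly $z$ points may be discarded?

## References

1. V. Arya, N. Garg, R. Khandekar, A. Meyerson, K. Munagala, V. Pandit. Local search heuristics for k-median and facility location problems. *SIAM J. Comput.*, 2004.
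2. S. Bhattacharya, M. Costa, E. Farokhnejad. Fully dynamic k-median with near-optimal update time and recourse. STOC 2025. arXiv:2411.03121.
3. S. Bhattacharya, M. Costa, N. Garg, S. Lattanzi, N. Parotsidis. Fully dynamic k-clustering with fast update time and small recourse. FOCS 2024. arXiv:2408.01325.
4. N. Buchbinder, R. Levin, Y. Yang. Competitively consistent clustering. ICML 2025.
5. T-H. H. Chan, S. H.-C. Jiang, T. Wu, M. Zhao. Online clustering with nearly optimal consistency. ICLR 2025.
6. V. Cohen-Addad, F. Grandoni, E. Lee, C. Schwiegelshohn, O. Svensson. A (2+ε)-approximation algorithm for metric k-median. STOC 2025.
7. C. Fan. Dynamic k-median with worst-case update time and recourse. arXiv:2611.17296, 2026.
8. H. Fichtenberger, S. Lattanzi, A. Norouzi-Fard, O. Svensson. Consistent k-clustering for general metrics. SODA 2021.
9. S. Forster, A. Skarlatos. Dynamic consistent k-center clustering with optimal recourse. SODA 2025.
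10. X. Guo, J. Kulkarni, S. Li, J. Xian. Consistent k-median: simpler, better and robust. arXiv:2008.06101, 2020.
11. A. Gupta, K. Tangwongsan. Simpler analyses of local search algorithms for facility location. arXiv:0809.2554, 2008.
12. K. Jain, V. Vazirani. Approximation algorithms for metric facility location and k-median problems using the primal-dual schema and Lagrangian relaxation. *J. ACM*, 2001.
13. J. Łącki, B. Haeupler, C. Grunau, V. Rozhoň, R. Jayaram. Fully dynamic consistent k-center clustering. SODA 2024.
14. S. Lattanzi, S. Vassilvitskii. Consistent k-clustering. ICML 2017.
15. S. Li, O. Svensson. Approximating k-median via pseudo-approximation. STOC 2013.
16. R. Mettu, C. G. Plaxton. The online median problem. *SIAM J. Comput.*, 2003.
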